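\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\mi}{\mathfrak m}
\newcommand{\vt}{\vartheta}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Rc}{\mathring R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
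\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Bumpy black holes]{Bumpy black holes: non-Myers--Perry solutions of the stationary vacuum Einstein equations in dimensions $D\ge6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper concerns the vacuum Einstein equations
\[
\Ric(g)=0
\]
in spacetime dimension $D\ge6$, for stationary, asymptotically flat black holes with spherical horizon. Through an analysis of the linearized problem along the singly spinning Myers--Perry family and a bifurcation argument, we prove that there is an unbounded sequence of spins, at each of which a curve of black holes that are not Myers--Perry branches off. These are the rippled, or bumpy, black holes conjectured by R. Emparan and R. C. Myers in 2003, which had been obtained numerically and by formal expansions. In particular, in every dimension $D\ge6$, a vacuum black hole is not determined by its mass, angular momenta, symmetry group and horizon topology. The main obstacle is that the second variation of the action has infinitely many negative directions. An explicit supersolution in Carter's frame isolates these directions for all spins. What remains has a finite Morse index, which grows at least linearly with the spin.
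\end{abstract}

\maketitle

\section{Introduction}

We consider Lorentzian solutions of
\begin{equation}\label{E}
\Ric(g)=0\qquad\text{on }\ \mathcal M=\R_t\times(1,\infty)_r\times\Sp^{n},
\end{equation}
where $D\ge6$, $n:=D-2$ and $m:=D-4$. Equation \eqref{E} is preserved by diffeomorphisms and by constant rescalings of $g$. Points of $\Sp^n$ are written $(e^{i\phi}\sin\theta,\omega\cos\theta)$ with $\omega\in\Sp^m$.

A tensor is called \emph{invariant} if it is preserved by $\R_t\times SO(2)_\phi\times O(m+1)$ and by $(t,\phi)\mapsto(-t,-\phi)$. An invariant metric has the form
\begin{equation}\label{block}
g=g_{\cO}+g_{tt}\,dt^2+2g_{t\phi}\,dt\,d\phi+g_{\phi\phi}\,d\phi^2+R^2g_{\Sp^m},
\end{equation}
with coefficients and a metric $g_\cO$ defined on $\cO=\{r>1,\ 0<\theta<\frac\pi2\}$.

By a \emph{spherical black hole} we mean a smooth invariant solution of \eqref{E} with spacelike slices $\{t=\text{const}\}$ and the following two properties.
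\begin{itemize}
\item In suitable Cartesian coordinates, $g$ differs from the Minkowski metric by $O(r^{3-D})$, and its first two derivatives are $O(r^{2-D})$ and $O(r^{1-D})$.
\item $g$ extends analytically across $r=1$, where it has a bifurcate Killing horizon with cross-section $\Sp^n$, generator $\partial_t+\Omega\partial_\phi$ and surface gravity $\kappa>0$.
\end{itemize}

\subsection{Background and main results}

We begin with the known uniqueness results. For $D=4$, B. Carter \cite{Ca} and D. C. Robinson \cite{Ro} showed that stationary axisymmetric vacuum black holes are Kerr. G. W. Gibbons, D. Ida and T. Shiromizu \cite{GIS} proved the uniqueness of static black holes in all dimensions. For $D=5$ there are black rings \cite{ER}. However, Y. Morisawa and D. Ida \cite{MI} proved that the solutions of R. C. Myers and M. J. Perry \cite{MP} are the only five-dimensional ones with spherical horizon and the standard action of $\R\times U(1)^2$. H. Kodama \cite{Ko} obtained perturbative uniqueness near the static limit in all dimensions.

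The singly spinning Myers--Perry metric with horizon radius $r_+$ and spin $a$ is
\begin{equation}\label{MP}
\begin{gathered}
-(\vt^0)^2+(\vt^1)^2+(\vt^2)^2+(\vt^3)^2+r^2\cos^2\theta\,g_{\Sp^m},\\
\vt^0=\sqrt{\tfrac\Delta\Sigma}\,(dt-a\sin^2\theta\,d\phi),\qquad
\vt^1=\sqrt{\tfrac\Sigma\Delta}\,dr,\\
\vt^2=\sqrt\Sigma\,d\theta,\qquad
\vt^3=\tfrac{\sin\theta}{\sqrt\Sigma}\,(\varrho^2d\phi-a\,dt).
\end{gathered}
\end{equation}
Here $\vt^\mu$ is Carter's coframe, and
\[
\varrho^2=r^2+a^2,\qquad\Sigma=r^2+a^2\cos^2\theta,\qquad
\Delta=\varrho^2-(r_+^2+a^2)(r_+/r)^{m-1}.
\]
Its angular velocity and surface gravity are
\begin{equation}\label{kO}
\Omega=\frac a{r_+^2+a^2},\qquad\kappa=\frac{r_+}{r_+^2+a^2}+\frac{m-1}{2r_+}.
\end{equation}
We denote by $g_a$ the metric \eqref{MP} with $r_+=1$.

For $D\ge6$ the spin is unbounded at fixed mass. R. Emparan and R. C. Myers \cite{EM} observed that, as $a\to\infty$, the region near the rotation axis approaches a black membrane. Membranes have the instability of R. Gregory and R. Laflamme \cite{GL}, and this led them to conjecture that black holes with rippled spherical horizons branch off the Myers--Perry family. The phase diagram proposed in \cite{EHNOR} contains an infinite sequence of such branches.

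The first zero modes were found numerically by \'O. Dias, P. Figueras, R. Monteiro, J. Santos and R. Emparan \cite{DFMSE}. Nonlinear solutions were computed for $D=6,7$ by \'O. Dias, J. Santos and B. Way \cite{DSW}, and for $D=6$ by R. Emparan, P. Figueras and M. Mart\'inez \cite{EFM}. Formal expansions in $1/D$ appear in \cite{ST}. Rigorous linear instability results are available for branes and strings \cite{Co,HW} and for the Riemannian Schwarzschild metric \cite{De}. As far as we know, neither the bumpy black holes nor their zero modes have been proved to exist in any dimension.

Our first result concerns the linearized problem at $g_a$. Put
\[
L_ak=-\Box k-2\Rc k,\qquad(\Rc k)_{\mu\nu}=R_{\mu\lambda\nu\sigma}k^{\lambda\sigma},\qquad
\bar k=k-\tfrac12(\tr k)g_a,
\]
and let $Q_a(k,k')=\int\la\overline{L_ak},k'\ra\,dv_a$, where $dv_a$ is the spacetime volume per unit time. In Section 2 we define a weighted H\"older space $\cX$ and an energy space $\cH\supset\cX$ of invariant symmetric two-tensors. Perturbations in $\cX$ are regular at the horizon and leave $\kappa$ and $\Omega$ unchanged.

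We split $\cH=\cH_+\oplus\cH_-$. The space $\cH_-$ consists of the tensors $u\,g_a+f\,\vt^0\vt^3$, and $\cH_+$ consists of the trace-free tensors without $\vt^0\vt^3$ component.

\begin{thm}\label{thmL}
Let $D\ge6$.
\begin{itemize}
\item[(i)] For every $a$, the form $Q_a$ is negative definite on $\cH_-$, and the form
\[
q_a(h):=\max_{z\in\cH_-}Q_a(h+z),\qquad h\in\cH_+,
\]
has a finite Morse index $\mi(a)$.
\item[(ii)] $\mi(0)=1$, and the set $\mathcal S$ of spins for which $L_a$ has a kernel in $\cX$ is locally finite.
\item[(iii)] There is $c=c(D)>0$ such that $\mi(a)\ge ca$ for all large $a$.
\end{itemize}
\end{thm}

\begin{defn}
A spin $a_0$ is a \emph{bumpy bifurcation point} if there is a real-analytic curve
\[
[0,\ve_0)\ni\ve\mapsto(a(\ve),k(\ve))\in\R\times\cX
\]
starting at $(a_0,0)$ with the following properties for $\ve>0$. The metric $g_{a(\ve)}+k(\ve)$ is a spherical black hole with the same $\kappa$ and $\Omega$ as $g_{a(\ve)}$, and it is not isometric to the exterior of any Myers--Perry black hole.
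\end{defn}

Set $a_*=\sqrt{(D-3)/(D-5)}$. The main theorem reads as follows.

\begin{thm}\label{main}
Let $D\ge6$. Every $a_0>a_*$ at which $\mi$ has different one-sided limits is a bumpy bifurcation point. These points form a sequence $a_1<a_2<\cdots$ tending to infinity, and for some $c>0$
\[
\sum_{a_j\le A}\dim\ker L_{a_j}\ge cA\qquad\text{for all large }A.
\]
\end{thm}

\begin{rem}
The Komar angular momentum $J$ of the new solutions is positive by continuity, so their mass is positive by Smarr's formula. For $D\ge6$, every positive mass and every $J$ are realized by a metric \eqref{MP}. Each new solution therefore shares its mass, angular momenta, symmetry group and horizon topology with a Myers--Perry black hole. By \cite{Ca,Ro,MI}, this cannot happen in the corresponding class for $D=4,5$.
\end{rem}

\begin{rem}
The curves we construct are local. We do not locate the $a_j$, show that the kernels are one-dimensional, or determine the shape of the ripples. The conjectured continuation to black rings and black Saturns \cite{EHNOR} is not addressed.
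\end{rem}

\subsection{The main difficulties and comparison with the Liouville equation}

We follow the strategy that W. Dai, L. Duan, C. Gui and Y. Li \cite{DDGL}, building on \cite{GGN}, used for $-\Delta_Nu=|x|^{N\alpha}e^u$. They follow an explicit family of solutions, detect jumps of its Morse index in a symmetry class, and bifurcate at the jumps. Their family is not isolated, because of scaling. They therefore prove a rigidity statement for the scale, and pass to the limit in normalized differences to show that the new solutions lie outside the family.

For \eqref{E}, this plan meets the following obstacles.
\begin{itemize}
\item The equation is not elliptic, even after fixing the gauge, since $\partial_t$ is spacelike in the ergoregion.
\item $Q_a$ is strongly indefinite. Besides the conformal direction \cite{GHP}, the rotation contributes infinitely many negative directions, so a Morse index is not defined a priori.
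\item The zero modes are not explicit and their multiplicity is unknown, so a degree argument does not apply.
\item A nontrivial zero of the gauge-fixed equation might be a rescaled Myers--Perry metric in other coordinates.
\end{itemize}

\subsection{Key ingredients of the proof}

To obtain ellipticity, we regard invariant tensors as complex tensors on $\R^2\times\Sp^n$. Complex sections of rotating black holes go back to \cite{BMY}, and the ellipticity of the stationary problem is the basis of the numerical method of \cite{AKW}.

The main new ingredient is the treatment of the indefinite directions. In Carter's frame, the restriction of $-Q_a$ to the tensors $f\vt^0\vt^3$ is a scalar Schr\"odinger form. We show that $\sqrt\Delta\,\sin\theta/(\Sigma\varrho^2)$ is a strict supersolution of it for every $a$ (Proposition \ref{key}). This defines the Morse index. It also gives a bound, uniform in $a$, which allows us to transplant many copies of the Gross--Perry--Yaffe negative mode \cite{GPY} from the membrane to $g_a$.

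To deal with the unknown multiplicity, we fix the gauge in a way that keeps the equation variational. Any jump of the index then forces bifurcation, by the Conley index argument used in \cite{SW}. Finally, $\kappa$ and $\Omega$ pin the two Myers--Perry parameters when $a>a_*$, and normalized differences exclude a change of coordinates (Proposition \ref{rigid}).

Section 2 sets up the working spaces. Section 3 contains the crucial estimates. Theorem \ref{thmL} is completed in Section 4, and Theorem \ref{main} is proved in Section 5.

\medskip
\noindent{\bf Notations.} From now on $r_+=1$ unless stated otherwise, and $F:=\Delta/\varrho^2\in[0,1)$. A prime denotes $d/dr$. We write $Q(k)=Q(k,k)$, and $*$ denotes a universal contraction. On invariant functions $\Sigma\Box=\cL_r+\cL_\theta$, where
\[
\cL_r=r^{-m}\partial_r(r^m\Delta\,\partial_r),\qquad
\cL_\theta=(\sin\theta\cos^m\theta)^{-1}\partial_\theta(\sin\theta\cos^m\theta\,\partial_\theta).
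\]
We normalize $dv_a=\Sigma\,r^m\sin\theta\cos^m\theta\,dr\,d\theta$. Since $1-F=(1+a^2)r^{1-m}\varrho^{-2}$, we have
\begin{equation}\label{F}
rF'\ge(m-1)(1-F).
\end{equation}

\section{The working spaces and the linearized operator at $g_a$}

\subsection{An elliptic formulation}

The frame dual to \eqref{MP} is
\begin{gather*}
E_0=\frac{\varrho^2\partial_t+a\partial_\phi}{\sqrt{\Delta\Sigma}},\qquad
E_1=\sqrt{\frac\Delta\Sigma}\,\partial_r,\qquad
E_2=\frac{\partial_\theta}{\sqrt\Sigma},\\
E_3=\frac{\partial_\phi+a\sin^2\theta\,\partial_t}{\sqrt\Sigma\sin\theta},\qquad
E_j=\frac{\hat e_j}{r\cos\theta}\quad(4\le j\le D-1),
\end{gather*}
where $(\hat e_j)$ is a local orthonormal frame of $\Sp^m$.

Let $M=\R^2\times\Sp^n$, with polar coordinates $(s,\tau)$ on $\R^2$ and $r=\sqrt{1+s^2}$. Let $G$ be the compact group generated by the rotations in $\tau$ and $\phi$, by $O(m+1)$, and by $(\tau,\phi)\mapsto(-\tau,-\phi)$. The complement of $M^\circ=\{s\sin\theta\cos\theta\ne0\}$ is a union of submanifolds of codimension at least two.

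In invariant tensors we make the substitution
\begin{equation}\label{sub}
\tau=i\kappa t,\qquad\phi-\Omega t\ \text{ renamed }\phi,\qquad\text{so that}\quad
\partial_t\mapsto i\kappa\partial_\tau-\Omega\partial_\phi .
\end{equation}
All components are independent of $(t,\phi)$. Hence a constant complex-linear change of these two coordinates commutes with covariant differentiation and with the computation of curvature.

Under \eqref{sub}, $g_a$ becomes a complex metric $\tilde g_a$ on $M^\circ$ with orthonormal frame $\mathbf E^a=(-iE_0,E_1,\dots,E_{D-1})$. The metric $b:=\tilde g_0$ is the Riemannian Schwarzschild metric on $M$. We denote its connection by $\nabla$ and its Hermitian norm by $|\cdot|$.

We \emph{represent} an invariant tensor by the tensor on $M^\circ$ whose components in $\mathbf E^0$ are the components of the given tensor in $\mathbf E^a$, and we use the same letter for both. Then $g_a$ is represented by $b$, and $\la\cdot,\cdot\ra$ by the complex-bilinear extension of $b$.

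Real invariant symmetric two-tensors correspond to the tensors $k=h+ie$, where $h$ and $e$ are real and $G$-invariant, $h$ is even under $\tau\mapsto-\tau$, and $e$ is odd. We call these tensors \emph{admissible}. Note that $e$ has only a $03$-component, and that invariant one-forms have only $dr$ and $d\theta$ components.

On the end of $M$ we use coordinates $(\tau,y)$, with $y\in\R^{n+1}$ and $|y|=r$.

\begin{lem}\label{frame}
There is a real-analytic automorphism $T_a$ of $TM\otimes\mathbb C$ with $T_a\mathbf E^0=\mathbf E^a$. In particular, $\tilde g_a$ extends to a nondegenerate analytic metric on $M$. Its volume form is a constant multiple of $dv_a$.

On invariant tensors, the covariant derivative of $g_a$ is represented by
\[
\cD_a=A_a\nabla+\Gamma_a .
\]
Here $A_a$ acts on the derivative index and is real, positive and diagonal in $\mathbf E^0$, while $\Gamma_a$ has order zero. Both are smooth on $M$ and depend analytically on $a\in\R$. On the end, $A_a-\diag(\kappa_a/\kappa_0,1,\dots,1)$ and $\Gamma_a$ are $r^{-2}$ times functions of $(a,1/r,y/r)$ that are analytic up to $1/r=0$.
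\end{lem}

\begin{proof}
The function $\Lambda=\Delta/s^2$ is positive and analytic in $s^2$, and $\Lambda=\kappa(1+a^2)$ at $s=0$. The frame $(\partial_\tau/s,\partial_s,\partial_\theta,\partial_\phi/\sin\theta,\hat e_j/\cos\theta)$ is mapped to $\mathbf E^a$ by
\begin{equation}\label{S}
S_a=P_a+\frac{i\Omega\,s^2d\tau}{\sqrt{\Lambda\Sigma}}\otimes\partial_\phi
+\frac{a\sin^2\theta\,d\phi}{\sqrt\Sigma}\otimes(i\kappa\partial_\tau-\Omega\partial_\phi),
\end{equation}
where, in that frame,
\[
P_a=\diag\Big(\frac{\kappa\varrho^2}{\sqrt{\Lambda\Sigma}},\ \frac{r\sqrt\Lambda}{\sqrt\Sigma},\
\frac1{\sqrt\Sigma},\ \frac1{\sqrt\Sigma},\ \frac1r,\dots,\frac1r\Big).
\]
The entries of $P_a$ are analytic in $s^2$ and $\cos^2\theta$. The first two agree at $s=0$, the next two are equal, and the last $n$ agree at $\cos\theta=0$. So $P_a$ is analytic on $M$. The forms $s^2d\tau$ and $\sin^2\theta\,d\phi$ are analytic as well, and $\det S_a=\kappa r^{1-m}/\Sigma$. The first assertions follow, with $T_a=S_aP_0^{-1}$.

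Put $A_a=P_aP_0^{-1}$. The derivative in the direction $X$ is represented by $\nabla_{T_aX}k$, plus a term of order zero with analytic coefficients. By \eqref{S}, $T_aX-A_aX$ is a combination of $\partial_\tau$ and $\partial_\phi$ with analytic coefficients. If $Z$ is one of these two fields, invariance gives $\nabla_Zk=\nabla Z*k$. This proves the formula for $\cD_a$ on compact sets.

Frame components do not depend on the linear substitution that is used. On the end we may therefore replace $\Omega$ by $0$ in \eqref{sub}. Then
\[
T_a=A_a+O(r^{-2})\otimes\partial_\phi+O(r^{-1})\otimes\partial_\tau
\]
is a constant invertible matrix plus $O(r^{-1})$, and it is analytic in $(a,1/r,y/r)$. Thus its derivatives and all Christoffel symbols are $O(r^{-2})$. Moreover, $\nabla\partial_\phi=O(1)$ and $\nabla\partial_\tau=O(r^{-n})$. This gives the stated form of $\Gamma_a$ on the end. The two expressions for $\Gamma_a$ agree on invariant tensors, and we join them by a fixed cut-off function of $r$.
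\end{proof}

In particular, integration by parts for $g_a$ can be carried out on $M$, without boundary terms at the horizon or at the axes.

\subsection{Fredholm properties}

Fix $\gamma\in(0,1)$. Let $C^{j,\gamma}_\lambda$ be the space of $G$-invariant tensors with finite norm
\[
\|k\|_{C^{j,\gamma}(\{r\le4\})}+\sup_{\rho\ge2}\rho^\lambda\|k(\rho\,\cdot)\|_{C^{j,\gamma}(\{1\le|y|\le2\})}.
\]
We take $\delta=n-\frac54$. Since $n\ge4$, we have $\frac{n+1}2<\delta<n-1$.

Let $\cX\subset C^{2,\gamma}_\delta$ and $\cY\subset C^{0,\gamma}_{\delta+2}$ be the real subspaces of admissible tensors. Let $\cH$ be the space of admissible tensors with
\[
\|k\|^2_\cH=\int(|\nabla k|^2+r^{-2}|k|^2)\,dv_0<\infty .
\]
Then $\cX\subset\cH$. Smooth tensors with compact support in $M^\circ$ are dense in $\cH$, because $M\setminus M^\circ$ has zero capacity. The same norm is used for one-forms.

Let $\cP_a$ be the real elliptic operator associated with the form $\int|A_a\nabla k|^2dv_a$. On invariant functions, $\cP_a=-\Box$.

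\begin{lem}\label{iso}
For $0<\lambda<n-1$, the map $\cP_a:C^{2,\gamma}_\lambda\to C^{0,\gamma}_{\lambda+2}$ is an isomorphism. The form $\int|A_a\nabla k|^2dv_a$ is equivalent to $\|k\|_\cH^2$.
\end{lem}

\begin{proof}
Since $n-1=m+1$, inequality \eqref{F} gives
\[
-\Sigma\Box\varrho^{-\lambda}
=\lambda\varrho^{-\lambda}\big[(m+1)F+rF'-\lambda Fr^2\varrho^{-2}\big]\ge c\,\varrho^{-\lambda},\qquad c>0 .
\]
This yields Hardy's inequality, and hence the second claim.

Given $y_0\in C^{0,\gamma}_{\lambda+2}$, solve $\cP_ak=y_0$ on $\{r\le\rho\}$ with zero boundary values. The solution is unique, so it is $G$-invariant. By Kato's inequality and the barrier above, $|k|\le C\|y_0\|\varrho^{-\lambda}$, with $C$ independent of $\rho$. Letting $\rho\to\infty$ and applying scaled Schauder estimates gives surjectivity. Injectivity follows from the maximum principle for $|k|$.
\end{proof}

\begin{prop}\label{fred}
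The operators $L_a:\cX\to\cY$ are Fredholm of index zero and depend analytically on $a$. The form $Q_a$ extends to a bounded symmetric form on $\cH$, which is continuous in $a$ and whose kernel is $\ker L_a\subset\cX$. For $k=h+ub+ie$ with $h\in\cH_+$,
\begin{equation}\label{split}
Q_a(k)=\int\Big(|A_a\nabla h|^2-\tfrac{D(D-2)}2|A_a\nabla u|^2-|A_a\nabla e|^2\Big)dv_a+\text{\rm a compact form}.
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{frame},
\[
L_a=\cP_a+O(r^{-2})\nabla+O(r^{-3}).
\]
The lower order terms are compact from $\cX$ to $\cY$, and they define a compact form on $\cH$. Trace and trace-free parts are orthogonal for the principal part, and so are even and odd parts. Together with Lemma \ref{iso}, this proves everything except the statement on the kernel.

Let $k\in\cH$ lie in the kernel of $Q_a$. After averaging test tensors over $G$, we see that $k$ is a weak solution of an elliptic system on $M$. So $k$ is smooth, and interior estimates on dyadic annuli give $k\in C^{2,\gamma}_{(n-1)/2}$. If $k\in C^{2,\gamma}_\lambda$, then $\cP_ak\in C^{0,\gamma}_{\lambda+3}$, and Lemma \ref{iso} gives $k\in C^{2,\gamma}_{\min\{\lambda+1,\delta\}}$. After finitely many steps, $k\in\cX$.
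\end{proof}

We shall use the following elementary fact. If a form is the sum of a coercive form and a compact form, and is positive on nonzero vectors, then it is coercive.

\section{Crucial estimates for the quadratic form}

\begin{prop}\label{key}
Let $k=\frac f{\sqrt2}(\vt^0\otimes\vt^3+\vt^3\otimes\vt^0)$ with $f\in C_c^\infty(\cO)$, and put
\[
w=\frac{\sqrt\Delta\,\sin\theta}{\Sigma\,\varrho^2}.
\]
Then
\begin{equation}\label{gs}
-Q_a(k)=\int\Big(w^2\big|d(f/w)\big|_{g_a}^2+\frac U\Sigma f^2\Big)dv_a
\end{equation}
for a function $U\ge4r^2/\Sigma$.
\end{prop}

\begin{proof}
\emph{Step 1. Reduction to a scalar form.} We have $\Sigma\,d\phi=a(dt-a\sin^2\theta\,d\phi)+(\varrho^2d\phi-a\,dt)$. Using this, we find $d\vt^p=\sum_q\Theta^p_q\wedge\vt^q$ for $p,q\in\{0,3\}$, where
\begin{gather*}
\Theta^0_0-\Theta^3_3=\Big(\frac{\Delta'}{2\Delta}-\frac{\partial_r\Sigma}\Sigma\Big)dr
-\Big(\cot\theta-\frac{\partial_\theta\Sigma}\Sigma\Big)d\theta,\\
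\Theta^0_3=-\frac{2a\sqrt\Delta\cos\theta}\Sigma\,d\theta,\qquad
\Theta^3_0=\frac{2ar\sin\theta}{\sqrt\Delta\,\Sigma}\,dr .
\end{gather*}

For $\alpha=1,2$, let $J_\alpha$ be the shape operator of the $(t,\phi)$-orbits in the direction $E_\alpha$. It is the self-adjoint part of the matrix $\Theta(E_\alpha)$ with respect to $\diag(-1,1)$. The skew-adjoint part is a boost with coefficient $\frac12(\Theta^0_3+\Theta^3_0)(E_\alpha)$, and it gives the derivative of the frame $(E_0,E_3)$ along $E_\alpha$.

Derivatives in the directions $E_1,E_2$ therefore contribute
\[
-|df|^2+|\Theta^0_3+\Theta^3_0|^2f^2
\]
to $\la\cD_ak,\cD_ak\ra$. As an endomorphism of the orbit plane, $k$ has square $-\frac12f^2\,\mathrm{Id}$. So derivatives along the orbits contribute
\[
2\sum_\alpha\tr(J_\alpha k^2J_\alpha)=-f^2\sum_\alpha\tr J_\alpha^2 .
\]
Derivatives along $\Sp^m$ vanish.

The orbits are flat. By the Gauss equation, the sectional curvature of their tangent plane is $K=-\sum_\alpha\det J_\alpha$. Hence $\la\Rc k,k\ra=-K\la k,k\ra=Kf^2$. Moreover,
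\[
\sum_\alpha(\tr J_\alpha^2-2\det J_\alpha)=|\Theta^0_0-\Theta^3_3|^2-|\Theta^0_3-\Theta^3_0|^2 .
\]
Adding the contributions, we obtain $-Q_a(k)=\int(|df|^2+Vf^2)\,dv_a$, with
\begin{align*}
V&=|\Theta^0_0-\Theta^3_3|^2-2|\Theta^0_3|^2-2|\Theta^3_0|^2\\
&=|d\log w_0|^2-\frac{8a^2(\Delta\cos^2\theta+r^2\sin^2\theta)}{\Sigma^3},
\qquad w_0:=\frac{\sqrt\Delta\sin\theta}\Sigma .
\end{align*}
Thus \eqref{gs} holds with $U=\Sigma\,(V-\Box w/w)$.

\emph{Step 2. The sign of $U$.} Put $z=a^2\cos^2\theta/\Sigma$, so that $1-z=r^2/\Sigma$. Direct differentiation gives $\cL_r\log\sqrt\Delta=m+1=-\cL_\theta\log\sin\theta$, and
\begin{equation}\label{logS}
\begin{aligned}
\Sigma\,\cL_r\log\Sigma&=2r\Delta'+(2m-2+4z)\Delta,\\
\Sigma\,\cL_\theta\log\Sigma&=-4a^2\cos^2\theta+(2m+2-4z)a^2\sin^2\theta .
\end{aligned}
\end{equation}
Hence $U_0:=\Sigma(V-\Box w_0/w_0)$ satisfies
\[
\Sigma U_0=\Sigma^2\Box\log\Sigma-8z\Delta-8(1-z)a^2\sin^2\theta .
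\]
We insert $r\Delta'=2r^2+(m-1)\varrho^2(1-F)$ and $zr^2=(1-z)a^2\cos^2\theta$. The result is
\[
U_0=2(m+1)(1-2z)+\frac{4(m-2)a^2+4z\varrho^2(1-F)}\Sigma .
\]

Now $w=w_0/\varrho^2$. With $\zeta=2r/\varrho^2$ we have $\Delta\zeta=2rF$, and so
\begin{align*}
U&=U_0+r^{-m}(r^m\Delta\zeta)'+2\Delta\zeta\,\partial_r\log w_0-\Delta\zeta^2\\
&=U_0+2(m+1)F+4rF'-8(1-z)F .
\end{align*}
We use $a^2/\Sigma\ge z$, $\varrho^2\ge\Sigma$ and \eqref{F}. This gives
\[
U\ge F\big[4(m-1)(1-z)+4(m-2)z\big]+(1-F)\big[6m-2-8z\big].
\]
Since $m\ge2$, both brackets are at least $4(1-z)$.
\end{proof}

\begin{prop}\label{neg}
For every $a$, the form $-Q_a$ is coercive on $\cH_-$. Moreover, there is a constant $C$, depending only on $D$, such that
\begin{equation}\label{unif}
\int_{\{\theta\le\pi/3\}}r^{-2}|e|^2\,dv_a\le-C\,Q_a(ie)\qquad\text{for all }a\text{ and all odd }e\text{ with }ie\in\cH .
\end{equation}
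\end{prop}

\begin{proof}
Since $g_a$ is Ricci-flat, $L_a$ preserves the splitting into trace and trace-free parts, and
\[
Q_a(ub)=-\tfrac{D(D-2)}2\int|du|^2_{g_a}\,dv_a .
\]
By \eqref{gs} and density, $Q_a(ie)<0$ for $e\neq0$. In view of \eqref{split}, $-Q_a$ is coercive on $\cH_-$.

For \eqref{unif}, take $f$ as in Proposition \ref{key} and fix $\theta\le\pi/3$. Then $\Sigma\ge\varrho^2/4$, $\Delta\le\varrho^2$ and $r\Delta'\le(m+1)\varrho^2$. By \eqref{logS} and the analogous formula for $\log\varrho^2$, we have $\cL_r\log w\ge-C_1$, with $C_1=C_1(D)$.

With $Z=\partial_r\log w$, integration by parts gives
\[
\int\Delta(f_r-Zf)^2r^mdr\ge\int(\Delta f_r^2-C_1f^2)\,r^mdr .
\]
Next, $-r^{1/2}\cL_rr^{-1/2}\ge\varrho^2/(4r^2)$, and therefore
\[
\int\Delta f_r^2\,r^mdr\ge\frac14\int\frac{\varrho^2}{r^2}f^2r^mdr .
\]
Finally, $C_1\le\varrho^2/(8r^2)+2C_1^2r^2/\varrho^2$ and $r^2/\varrho^2\le U/4$. Combining these inequalities,
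\[
\frac18\int\frac{\varrho^2}{r^2}f^2r^mdr\le\int\Big(\Delta(f_r-Zf)^2+\frac{C_1^2}2\,Uf^2\Big)r^mdr .
\]
Integrate in $\theta$, and use $\varrho^2\ge\Sigma$, \eqref{gs} and density.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmL}(i)]
By Proposition \ref{neg}, the maximum defining $q_a(h)$ is attained at the unique element of $h+\cH_-$ that is $Q_a$-orthogonal to $\cH_-$. Thus $q_a$ is a bounded quadratic form, continuous in $a$, and $q_a\ge Q_a$ on $\cH_+$. By \eqref{split}, $q_a$ is the sum of a coercive form and a compact form. So its index is finite.
\end{proof}

The same description shows that the projection $\pi_+:\cH\to\cH_+$ maps $\ker L_a$ isomorphically onto $\ker q_a$. In particular, $\mi$ is locally constant outside $\mathcal S$.

The next estimate controls the gauge. Let $\beta k=\dv\bar k$, with the divergence of $g_a$. We write $\mathfrak L_\xi$ for the Lie derivative along the vector field dual to a one-form $\xi$. Since $g_a$ is Ricci-flat, $\beta(\mathfrak L_\xi g_a)=\Box\xi$.

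\begin{lem}\label{gauge}
On real invariant one-forms with $\|\xi\|_\cH<\infty$,
\[
B_a(\xi):=\frac12\int\la\overline{\mathfrak L_\xi g_a},\mathfrak L_\xi g_a\ra\,dv_a
=\int\la\cD_a\xi,\cD_a\xi\ra\,dv_a\ge c\|\xi\|^2_\cH ,
\]
where $c>0$ is locally uniform in $a$.
\end{lem}

\begin{proof}
Integration by parts and $\Ric(g_a)=0$ give the stated identity, and also
\[
B_a(\xi)=\int\big(d\xi(E_1,E_2)^2+(\dv\xi)^2\big)dv_a\ge0 .
\]
By Lemmas \ref{frame} and \ref{iso}, $B_a$ is the sum of a coercive form and a compact form.

Suppose that $B_a(\xi)=0$. Then $\Box\xi=0$, so $\xi$ is smooth and $|\xi|=O(r^{-(n-1)/2})$. Since $M$ is simply connected, $\xi=du$ for an invariant function $u$, and $\cP_au=0$. Because $(n-1)/2>1$, the function $u$ has a limit at infinity. By the maximum principle $u$ is constant, so $\xi=0$. Thus $B_a$ is coercive. It is continuous in $a$, which gives the local uniformity.
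\end{proof}

\section{The Morse index of $g_a$: completion of the proof of Theorem \ref{thmL}}

\subsection{The static solution}

For $d\ge2$, let $b_d$ be the Riemannian Schwarzschild metric on $\R^2\times\Sp^d$ with horizon at $r=1$. Thus $b=b_n$. Put $x=r^{1-d}$.

The curvature of $b_d$ is diagonal. The sectional curvatures are $\frac{d(d-1)}2xr^{-2}$ along $\R^2$, $-\frac{d-1}2xr^{-2}$ on mixed planes, and $xr^{-2}$ along the sphere. Let
\[
H_d=\frac{\diag(d,d,-2,\dots,-2)}{\sqrt{2d(d+2)}} .
\]
On trace-free tensors, $2\Rc$ has the eigenvalue $(d-1)(d+2)xr^{-2}$ on $H_d$, and the eigenvalue $(d-1)xr^{-2}$ on mixed tensors. Its other eigenvalues are negative.

The tensor $H_d$ is parallel along $\R^2$. For a unit vector $e_j$ tangent to the sphere,
\begin{equation}\label{dH}
\nabla_{e_j}H_d=\sqrt{\frac{d+2}d}\,\frac{\sqrt{1-x}}r\cdot\frac{e_j\otimes e_r+e_r\otimes e_j}{\sqrt2},
\end{equation}
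where $e_r$ is the unit radial vector. So the Lichnerowicz energy of $\varphi(r)H_d$ is
\begin{equation}\label{test}
I_d(\varphi)=\int_1^\infty\Big[(1-x)\varphi'^2+\frac{d+2}{r^2}\big(1-x-(d-1)x\big)\varphi^2\Big]r^d\,dr .
\end{equation}
An elementary integration gives $I_d(r^{-d-2})=-\frac{d-1}{d+5}<0$. This reflects the negative mode of \cite{GPY}.

The following nondegeneracy statement is close to the mode analysis of \cite{Ko}. We give a direct proof.

\begin{prop}\label{static}
We have $\mi(0)=1$ and $\ker L_0=\{0\}$.
\end{prop}

\begin{proof}
Here $d=n$. The operator $L_0$ commutes with $\tau\mapsto-\tau$, so $q_0=Q_0$ on $\cH_+$. By \eqref{test}, $q_0$ has a negative direction. It suffices to show that $q_0$ is positive definite on a hyperplane, since it then cannot be nonpositive on a two-dimensional subspace.

Write $h\in\cH_+$ as $h=pH_n+v+h_1$. Here $p$ is a function, $v$ is mixed, and $h_1$ is orthogonal to $H_n$ and to the mixed tensors. This splitting is parallel along radial geodesics.

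In $|\nabla h|^2$ we keep the radial derivatives and the $H_n$-component of the spherical derivatives. We use \eqref{dH} and the inequality
\[
|X-Y|^2\ge\tfrac{n-1}{n+1}|X|^2-\tfrac{n-1}2|Y|^2 .
\]
With $\hat\nabla$ the gradient on the unit sphere, this gives
\begin{align*}
|\nabla h|^2-2\la\Rc h,h\ra\ge{}&(1-x)\big(p_r^2+(\partial_r|v|)^2+|\nabla_{\partial_r}h_1|^2\big)\\
&+\frac{n-1}{r^2}\Big[\frac{|\hat\nabla p|^2}{n+1}-(n+2)xp^2
-\Big(\frac{n+2}{2n}(1-x)+x\Big)|v|^2\Big].
\end{align*}
Using $r^{-\lambda}$ as a supersolution, we have, for every $\lambda$,
\begin{equation}\label{hardy}
\int(1-x)u_r^2\,r^ndr\ge\int\lambda\big[(n-1-\lambda)(1-x)+(n-1)x\big]u^2r^{n-2}dr .
\end{equation}
Write $p=\bar p(r)+p_1$, where $p_1$ has zero spherical mean. We treat $v$, $p_1$ and $\bar p$ in turn.

For $|v|$, take $\lambda=\frac{n-1}2$ in \eqref{hardy}. The remaining coefficient of $r^{-2}|v|^2$ is
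\[
\frac{(n-1)(n+1)(n-4)}{4n}(1-x)+\frac{(n-1)(n-3)}2\,x>0 .
\]

The antipodal map of $\Sp^n$ is the composition of an element of $O(m+1)$ with the rotation by $\pi$ in $\phi$. So $p_1$ is even, and $\int_{\Sp^n}|\hat\nabla p_1|^2\ge2(n+1)\int_{\Sp^n}p_1^2$. Take $\lambda=n$ in \eqref{hardy}. The remaining coefficient of $r^{-2}p_1^2$ is $(n-2)(1-x)>0$.

Finally, $Y=2x-3x^2$ solves
\[
-r^{-n}\big(r^n(1-x)Y'\big)'=4(n-1)^2xr^{-2}Y
\]
and vanishes only at $x=\frac23$. If $\bar p$ also vanishes there, then Picone's identity on each side of that point gives
\[
\int(1-x)\bar p'^2r^ndr\ge4(n-1)^2\int x\bar p^2r^{n-2}dr .
\]
Since $4(n-1)>n+2$, the contribution of $\bar p$ is positive unless $\bar p=0$.

The contribution of $h_1$ is positive unless $h_1=0$. Hence $q_0$ is positive definite on the hyperplane $\{\bar p=0\text{ at }x=\frac23\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmL}(ii)]
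The operators $L_a$ form an analytic family of Fredholm operators of index zero, and $L_0$ is invertible. By the analytic Fredholm theorem, $\mathcal S$ is locally finite.
\end{proof}

\subsection{The ultraspinning regime}

\begin{proof}[Proof of Theorem \ref{thmL}(iii)]
By \eqref{test}, there is a smooth function $\varphi$ supported in some interval $[1,r_0]$ with
\[
\int\varphi^2r^mdr=1,\qquad I_m(\varphi)=-2c_0<0 .
\]
Choose $\ell>0$ and a nonzero $\eta_0\in C_c^\infty(0,\ell)$ with $2\int\eta_0'^2\le c_0\int\eta_0^2$.

Following \cite{EM}, put $\sigma=a\sin\theta$ and $X=\sigma e^{i\phi}\in\R^2$. This identifies $\{\theta<\frac\pi2\}$ with an open subset of $(\R^2\times\Sp^m)\times\R^2$.

Consider the endomorphism that takes $(\partial_\tau/s,\partial_s,\partial_\sigma,\partial_\phi/\sigma,\hat e_j)$ to $\mathbf E^a$. By \eqref{S} and \eqref{kO}, it is a smooth function of the point of $\R^2\times\Sp^m$, of $1/a$ and of $X/a$, near $1/a=0$ and $X/a=0$. There it reduces to the map that gives the standard orthonormal frame of the membrane metric $b_m+|dX|^2$.

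Let $L_\infty$ be the Lichnerowicz operator of the membrane. Let $\ve$ be small and $a\ge1/\ve$. On $\{r\le r_0,\ \sigma\le\ve a\}$ we then have, in frame components,
\begin{equation}\label{close}
|L_ah-L_\infty h|\le C\ve\sum_{j\le2}|\nabla_\infty^jh|,\qquad
dv_a=(1+O(\ve))\,r^m\sigma\,dr\,d\sigma .
\end{equation}
Here $\nabla_\infty$ is the connection of the membrane, and the constants do not depend on $\ve$ or $a$.

Let $\mathcal V$ be the space of tensors $h=\varphi(r)\eta(\sigma)H_m$, extended by zero in the directions $E_2$ and $E_3$, where
\[
\eta\in\operatorname{span}\{\eta_0(\cdot-j\ell):\ 1\le j\le\ve a/\ell-1\}.
\]
These tensors are smooth on $M$ and belong to $\cH_+$. Put $\|h\|^2=\int\eta^2\sigma\,d\sigma$.

The translates of $\eta_0$ have disjoint supports, and $\sigma$ varies by a factor of at most two on each support. Hence the $L^2$ norms of $\nabla^j_\infty h$, $j\le2$, are at most $C\|h\|$, and
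\[
\int\la L_\infty h,h\ra\,r^m\sigma\,dr\,d\sigma=\int(\eta'^2-2c_0\eta^2)\,\sigma\,d\sigma\le-c_0\|h\|^2 .
\]
By \eqref{close}, $Q_a(h)\le(-c_0+C\ve)\|h\|^2$.

The tensor $L_\infty h$ has no $03$-component. So \eqref{close} and the uniform estimate \eqref{unif} give
\[
|Q_a(h,ie)|\le C\ve\|h\|\sqrt{-Q_a(ie)} .
\]
Pure traces are $Q_a$-orthogonal to $h$ and to $ie$. Therefore
\[
q_a(h)\le(-c_0+C\ve+C\ve^2)\|h\|^2 .
\]
Fix $\ve$ so small that the bracket is negative. Then $\mi(a)\ge\dim\mathcal V\ge\ve a/\ell-2$.
\end{proof}

\section{The bifurcation result: proof of Theorem \ref{main}}

\subsection{A variational gauge}

For small $k\in\cX$, put $g=g_a+k$. Let $\mathcal G$ be $(\det g/\det g_a)^{1/2}$ times the Einstein tensor of $g$, with indices raised by $g$ and then lowered by $g_a$. Define
\[
\cE(a,k)=\frac\Sigma{r^2}\Big(2\mathcal G-\overline{\mathfrak L_{\beta k}g_a}\Big),\qquad
(y_0,k)=\int\la y_0,k\ra\,dv_0 .
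\]
The pairing is bounded and nondegenerate on $\cY\times\cX$, and $dv_a=\Sigma r^{-2}dv_0$.

The linearization of $2\Ric$ at $g_a$ is $L_ak+\mathfrak L_{\beta k}g_a$. Hence
\begin{equation}\label{struct}
\cE(a,k)=\frac\Sigma{r^2}\Big(\overline{L_ak}+p_1(k)*\cD_a^2k+p_2(k)*\cD_ak*\cD_ak\Big),
\end{equation}
where $p_1,p_2$ are universal analytic functions and $p_1(0)=0$. By Lemma \ref{frame}, $\cE$ is a real-analytic map from a neighbourhood of $\R\times\{0\}$ in $\R\times\cX$ to $\cY$. Its linearization $\mathcal A_a=D_k\cE(a,0)$ satisfies $(\mathcal A_ak,k')=Q_a(k,k')$.

\begin{lem}\label{pot}
The function $\mathcal I(a,k)=\int_0^1(\cE(a,\lambda k),k)\,d\lambda$ satisfies $D_k\mathcal I(a,k)k'=(\cE(a,k),k')$.
\end{lem}

\begin{proof}
For compactly supported $k'$, the number $(\cE(a,k),k')$ is the first variation of
\[
-2\int\mathrm{Scal}(g)\,dv_g+\int\la\beta k,\beta k\ra\,dv_a ,
\]
where both integrals are taken over a large compact subset of $M$. Hence $(D_k\cE(a,k)k',k'')$ is symmetric in compactly supported $k',k''$. By cutting off and dominated convergence, the symmetry extends to $\cX$. The lemma now follows from the Poincar\'e lemma.
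\end{proof}

\begin{prop}\label{bh}
Let $a$ vary in a compact set. If $\cE(a,k)=0$ and $\|k\|_\cX$ is small enough, then $\beta k=0$, and $g=g_a+k$ is a spherical black hole with the same $\kappa$ and $\Omega$ as $g_a$.
\end{prop}

\begin{proof}
By \eqref{struct} and Lemma \ref{frame}, near each point of $M$ the tensor $k$ solves a quasilinear elliptic system with analytic coefficients. So $k$ is real-analytic \cite{Mo}.

Put $\xi=\beta k$. The contracted Bianchi identity gives $\int\la\mathcal G,\mathfrak L_\xi g\ra\,dv_a=0$. Pairing the equation with $\mathfrak L_\xi g=\mathfrak L_\xi g_a+\mathfrak L_\xi k$, we find
\[
2B_a(\xi)=-\int\la\overline{\mathfrak L_\xi g_a},\mathfrak L_\xi k\ra\,dv_a\le C\|k\|_\cX\|\xi\|_\cH^2 .
\]
By Lemma \ref{gauge}, $\xi=0$. Then $\mathcal G=0$, so $\Ric(g)=0$.

Since $k$ is small in Carter's frame, $g$ is Lorentzian. Its slices are spacelike, because
\[
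\Big|\frac{\vt^0(\partial_\phi)}{\vt^3(\partial_\phi)}\Big|
=\frac{|a|\sqrt\Delta\sin\theta}{\varrho^2}\le\frac{|a|}{\sqrt{1+a^2}}<1 .
\]

On the end, \eqref{struct} shows that the Euclidean Laplacian of each component of $k$ lies in $C^{0,\gamma}_{\delta+3}$. Since $\delta+3>n+1$, the Newtonian potential gives $k\in C^{2,\gamma}_{n-1}$. The metric $g_a$ has the required decay in the coordinates $(\varrho e^{i\phi}\sin\theta,\,r\omega\cos\theta)$. Hence so does $g$.

It remains to examine the horizon. Under \eqref{sub}, $g$ becomes an analytic complex metric on $M$ that is invariant under rotations in $\tau$. Put $\zeta=se^{i\tau}$. By expanding in power series, we see that near $s=0$ this metric is a quadratic expression in $\bar\zeta d\zeta$, $\zeta d\bar\zeta$ and one-forms on $\Sp^n$, plus a multiple of $d\zeta\,d\bar\zeta$. Its coefficients are analytic in $\zeta\bar\zeta$ and in the point of $\Sp^n$.

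Undoing \eqref{sub} replaces $\zeta$ and $\bar\zeta$ by the Kruskal coordinates $se^{-\kappa t}$ and $se^{\kappa t}$. In these coordinates $g$ extends analytically to the region where their product is small. The extension is Lorentzian, since $k$ is small, and it is Ricci-flat by analyticity. The field $\partial_t+\Omega\partial_\phi$ is $\kappa$ times the boost of the Kruskal plane. So it generates a bifurcate Killing horizon with surface gravity $\kappa$ and cross-section $\Sp^n$.
\end{proof}

\subsection{Bifurcation at a jump of the index}

Let $a_0\in\mathcal S$, and let $k_1,\dots,k_d$ be a basis of $\ker L_{a_0}$. The projection $\pi_+$ is injective on this kernel. We can therefore choose smooth, compactly supported $y_1,\dots,y_d\in\cH_+$ with $(y_i,k_j)=\delta_{ij}$. Put
\[
\cH'=\{k\in\cH:\ (y_i,k)=0\text{ for all }i\}.
\]
Then $\cH_-\subset\cH'$.

The operator $\mathcal A_{a_0}$ is symmetric and has index zero, so the $y_i$ span a complement of its range. By the implicit function theorem, for $(a,t)$ near $(a_0,0)\in\R\times\R^d$ there are unique small $\mathsf w(a,t)\in\cX\cap\cH'$ and $c(a,t)\in\R^d$ such that
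\begin{equation}\label{LS}
\cE\big(a,k(a,t)\big)=\sum_ic_i(a,t)\,y_i,\qquad k(a,t):=\sum_it_ik_i+\mathsf w(a,t).
\end{equation}
These maps are analytic. They vanish at $t=0$, and $D_t\mathsf w(a_0,0)=0$.

Let $\Phi_a(t)=\mathcal I(a,k(a,t))$. By Lemma \ref{pot}, $\nabla\Phi_a=c(a,\cdot)$. Thus critical points of $\Phi_a$ give zeros of $\cE$.

\begin{prop}\label{bif}
If $\mi$ has different one-sided limits at $a_0$, then there is an analytic curve $(a(\ve),t(\ve))$ starting at $(a_0,0)$ such that $t(\ve)\ne0$ and $\nabla\Phi_{a(\ve)}(t(\ve))=0$ for small $\ve>0$. The difference of the two limits is at most $d$.
\end{prop}

\begin{proof}
Put $k_i(a)=\partial_{t_i}k(a,0)$. By \eqref{LS}, $\mathcal A_ak_i(a)$ lies in the span of the $y_j$. So $k_i(a)$ is $Q_a$-orthogonal to $\cH'$, and in particular to $\cH_-$. Moreover,
\[
\partial_{ij}\Phi_a(0)=Q_a(k_i(a),k_j(a))=q_a(\pi_+k_i(a),\pi_+k_j(a)).
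\]
It follows that $\cH_+$ is the $q_a$-orthogonal sum of $\cH_+\cap\cH'$ and the span of the $\pi_+k_i(a)$.

The form $q_{a_0}$ is nondegenerate on $\cH_+\cap\cH'$, because this space is a complement of its kernel. So the index of $q_a$ on this space is a constant $\mi_0$ for $a$ near $a_0$. Therefore
\[
\mi(a)=\mi_0+\operatorname{ind}D^2\Phi_a(0),
\]
and $D^2\Phi_a(0)$ is nondegenerate for $a\neq a_0$ near $a_0$. This proves the last assertion. It also shows that the Morse index of the critical point $0$ changes at $a_0$.

Suppose that $(a_0,0)$ is not in the closure of
\[
\mathcal Z=\{(a,t):\ t\ne0,\ \nabla\Phi_a(t)=0\}.
\]
Then, for all $a$ near $a_0$, a fixed small closed ball contains no critical point of $\Phi_a$ other than $0$. The ball is thus an isolating neighbourhood for the flows of $-\nabla\Phi_a$, with invariant set $\{0\}$.

By the continuation theorem \cite{Con}, its Conley index does not depend on $a$. But the Conley index of a nondegenerate critical point of Morse index $p$ is the pointed sphere $\Sp^p$. This is a contradiction.

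So $(a_0,0)$ lies in the closure of the semianalytic set $\mathcal Z$. The curve selection lemma \cite{Lo} provides an analytic curve that starts at $(a_0,0)$ and then lies in $\mathcal Z$.
\end{proof}

\subsection{Rigidity of the parameters}

\begin{prop}\label{rigid}
Let $a_0\in\mathcal S$ with $a_0>a_*$. If $(a,t)\in\mathcal Z$ is close enough to $(a_0,0)$, then $g_a+k(a,t)$ is not isometric to the exterior of any Myers--Perry black hole.
\end{prop}

\begin{proof}
Suppose the contrary along a sequence $(a^l,t^l)\to(a_0,0)$. Write $k^l=k(a^l,t^l)$ and $g^l=g_{a^l}+k^l$. Let $\hat g^l$ be the Myers--Perry metric that is isometric to $g^l$.

\emph{Step 1. The metric $\hat g^l$ equals $g_{a^l}$.} Recall that the connected isometry group of a Myers--Perry exterior is $\R\times K$. Here $K\subset SO(D-1)$ is the connected stabilizer of the angular momentum two-form, and it acts linearly on $\R^{D-1}$; see \cite[Section 4]{ER2}.

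The isometry carries $SO(2)\times SO(m+1)$ into $K$. The fixed set of $SO(m+1)$ in $\mathcal M$ has dimension three. So $SO(m+1)$ fixes a two-plane of $\R^{m+3}$ and acts as the full rotation group of the orthogonal complement. Since $m+1\ge3$, the angular momentum form is supported on that plane.

Hence $\hat g^l$ has the form \eqref{MP}, with parameters $\hat r_l$ and $\hat a_l\ge0$, and $\partial_\phi$ corresponds to $\pm\partial_\phi$. Also $\partial_t$ corresponds to $\pm\partial_t$, since these are the only Killing fields that commute with the rotations and whose squared norm tends to $-1$.

It follows that $\hat g^l$ and $g^l$ have the same $\kappa$ and $\Omega$. By Proposition \ref{bh}, these are the values for $g_{a^l}$.

The maximum of $R$ on the horizon is $\hat r_l$, so $\hat r_l\to1$. The formula for $\kappa$ in \eqref{kO} then gives $\hat a_l\to a_0$. With $x=a/r_+$, we have
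\[
\frac\Omega\kappa=\frac{2x}{m+1+(m-1)x^2},
\]
and this is strictly decreasing for $x>a_*$. Hence $\hat a_l/\hat r_l=a^l$ for large $l$. Comparing $\kappa$ once more gives $\hat r_l=1$.

Both metrics have the form \eqref{block}. So $g^l=\psi_l^*g_{a^l}$, where $\psi_l$ is a diffeomorphism of $\cO$.

\emph{Step 2. The normalized difference is a Lie derivative.} After passing to a subsequence, $k^l/|t^l|$ converges in $\cX$ to a nonzero $k\in\ker L_{a_0}$. By Proposition \ref{bh}, $\beta k=0$.

For a metric of the form \eqref{block}, put $W=(g_{t\phi}^2-g_{tt}g_{\phi\phi})^{1/2}$ and $\Psi[g]=(W,R)$. Then
\[
\Psi[g_a]=(\sqrt\Delta\sin\theta,\ r\cos\theta).
\]
Since $\Delta'>0$, this map is a diffeomorphism of $\cO$ onto the open quadrant. Therefore $\psi_l=\Psi[g_{a^l}]^{-1}\circ\Psi[g^l]$.

It follows that $(\psi_l-\mathrm{id})/|t^l|$ converges in $C^2_{\rm loc}(\cO)$ to a vector field $\xi$, and that
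\[
k=\mathfrak L_\xi g_{a_0}\quad\text{on }M^\circ,\qquad
|\xi(\log W)|+|\xi(\log R)|\le C|k| .
\]
The last bound says that
\[
\frac{\Delta'}{2\Delta}\xi^r+\cot\theta\,\xi^\theta=O(|k|),\qquad
\frac{\xi^r}r-\tan\theta\,\xi^\theta=O(|k|).
\]
For large $r$ it gives $\xi^r=O(r|k|)$ and $\xi^\theta=O(|k|)$. So $|\xi|=O(r^{1-\delta})$.

\emph{Step 3. The field $\xi$ vanishes.} The second covariant derivatives of $\xi$ with respect to $\tilde g_{a_0}$ are linear combinations of $\mathrm{Rm}*\xi$ and the first derivatives of $k$. So $\xi$ and its first derivative satisfy a linear ordinary differential equation along curves, with coefficients that are smooth on $M$.

Since $M\setminus M^\circ$ has codimension at least two, nearby points of $M^\circ$ can be joined in $M^\circ$ by curves of length comparable to their distance. Hence $\xi$ and its first derivative extend to locally Lipschitz fields on $M$. By the same equation, $\xi$ is smooth.

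Now $\Box\xi=\beta k=0$, and scaled interior estimates give $|\nabla\xi|=O(r^{-\delta})$. Since $2\delta>n+1$, we have $\|\xi\|_\cH<\infty$ and $B_{a_0}(\xi)=0$. Lemma \ref{gauge} gives $\xi=0$. Thus $k=0$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $a_0>a_*$ be a point at which $\mi$ has different one-sided limits. Then $a_0\in\mathcal S$. Proposition \ref{bif} gives an analytic curve of nonzero solutions of $\cE=0$ issuing from $(a_0,0)$. After we shorten the curve, Proposition \ref{bh} shows that these solutions are spherical black holes with the stated $\kappa$ and $\Omega$. By Proposition \ref{rigid}, none of them is Myers--Perry. So $a_0$ is a bumpy bifurcation point.

By Theorem \ref{thmL}, the function $\mi$ is finite, is locally constant outside the locally finite set $\mathcal S$, and satisfies $\mi(a)\ge ca$ for large $a$. So its jumps beyond $a_*$ form a sequence $a_j\to\infty$. By Proposition \ref{bif}, the jump at $a_j$ is at most $\dim\ker L_{a_j}$. Summing the jumps gives the asserted lower bound, with a smaller constant $c$.
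\end{proof}

\end{document}
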